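\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}

\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{center}\Large{\bfseries{\scshape Non-Isomorphic Groups That Binary Quantifiers\\ Cannot Tell Apart}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ and $H$ be groups of order $N$. In the \emph{binary bijective pebble game}, the second level of Hella's hierarchy, Duplicator repeatedly proposes a bijection $G \to H$ and Spoiler tests it on two elements at once. On graphs, this game decides isomorphism with two pebbles. Grochow and Levet proved that seven pebbles identify every group without abelian normal subgroups, and left open whether a bounded number suffices for all finite groups. We show that it does not. For every prime $p$ we construct non-isomorphic $p$-groups of class 2 on which Spoiler needs $\Omega(\log_p N)$ pebbles, which is optimal up to the constant. It follows that fixed-point logic with all binary generalized quantifiers cannot express every polynomial-time property of finite groups. We also construct groups that are told apart by 15 pebbles in the binary game but need $\Omega(\log_p N)$ pebbles in the unary game. Thus Hella's hierarchy has exactly three levels on finite groups.
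\end{abstract}

\section{Introduction}

For two finite groups $G$ and $H$ of the same order, the \emph{$d$-ary game with $k$ pebbles} is played by Spoiler and Duplicator as follows. There are $k$ pairs of pebbles, initially off the board. In each round Spoiler picks up at most $d$ pairs, Duplicator chooses a bijection $F \colon G \to H$, and Spoiler puts each pair in his hand on elements $g$ and $F(g)$, with $g \in G$ of his choice. Spoiler wins as soon as the correspondence between the pebbled elements fails to extend to an isomorphism between the subgroups that they generate. Duplicator wins if she can prevent this forever. We call the game \emph{unary} when $d = 1$ and \emph{binary} when $d = 2$.\footnote{This is Version II of the game in~\cite{BS,GL}. In Version I only relations of the form $g = g'$ and $gg' = g''$ between pebbled elements are checked, so our lower bounds hold for that version too.}

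These games were introduced for general structures by Hella~\cite{Hella89,Hella96}. He proved that if Duplicator wins, then the two structures satisfy the same sentences of $\mathcal{L}^k_{\infty\omega}(\mathbf{Q}_d)$, the infinitary logic with $k$ variables and all generalized quantifiers of arity at most $d$. (A group is regarded here as a set with the ternary relation $gg' = g''$.) The unary game corresponds to the Weisfeiler--Leman algorithm, which fails to decide graph isomorphism in bounded dimension by the theorem of Cai, F\"urer and Immerman~\cite{CFI}. The binary game is much stronger. Its logic may define an edge-coloured graph on the elements of the group, ask for the isomorphism type of that graph, and use the answers to define further graphs. On graphs themselves Spoiler wins the binary game in one round, since a bijection that is not an isomorphism is wrong on some pair. For the same reason he wins the ternary game with three pebbles on any two non-isomorphic groups. Hence $d = 2$ is the last level at which groups can be hard.

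For any $d$, Spoiler can distinguish a group of order $N$ from all others with $\log_2 N$ pebbles, or $\log_p N$ for a $p$-group, by pebbling a generating set. The study of the unary game on groups was begun by Brachter and Schweitzer~\cite{BS}. They encoded the graphs of~\cite{CFI} in $p$-groups and found that the resulting groups have Weisfeiler--Leman dimension only 3. They later showed that bounded dimension detects many classical invariants~\cite{BS2}. Logarithmic lower bounds were proved for weaker tests: by Wilson~\cite{Wilson} for the comparison of subgroups with few generators, and by Grochow and Levet~\cite{GLpar} for the count-free game (see also~\cite{CL}). Grochow and Levet were the first to consider the binary game on groups, and they proved the following theorem.

\begin{theorem}[Grochow and Levet~\cite{GL}]
Let $G$ be a finite group with no non-trivial abelian normal subgroup, and let $H \not\cong G$. Then Spoiler wins the binary game on $G$ and $H$ with 7 pebbles in 7 rounds.
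\end{theorem}

They left the general case open, and we know of no super-constant lower bound for the binary game on groups in the literature.

\begin{question}[Grochow and Levet~\cite{GL}]\label{question}
Is there a constant $k$ such that Spoiler wins the binary game with $k$ pebbles on every pair of non-isomorphic finite groups?
\end{question}

We answer this question in the negative. In the worst case, pebbling a generating set is within a constant factor of the best strategy.

\begin{theorem}\label{mainThm}
For every prime $p$ and every $k \geq 2$ there are two non-isomorphic $p$-groups, of the same order $N \leq p^{10000k}$, on which Duplicator wins the binary game with $k$ pebbles. Both groups have nilpotency class 2, exponent $p$ (or 4 if $p = 2$), and an elementary abelian normal subgroup of index $p^{11}$.
\end{theorem}

The same construction gives very large families. Recall that there are $p^{(2/27 + o(1))m^3}$ groups of order $p^m$~\cite{Higman,Sims}. For fixed $k$, the size of the next family is a fixed power of this number.

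\begin{theorem}\label{manyThm}
There are absolute constants $C, c > 0$ with the following property. For every prime $p$, every $k \geq 2$ and every $m \geq Ck$, there are at least $p^{cm^3/k}$ pairwise non-isomorphic groups of order $p^m$ such that Duplicator wins the binary game with $k$ pebbles on any two of them.
\end{theorem}

Hella~\cite{Hella96} used his games to show that quantifiers of bounded arity cannot give a logic for polynomial time. His structures have relations of ever larger arity. For groups we obtain the corresponding statement for the largest arity for which it can hold.

\begin{corollary}\label{ptimeCor}
There is an isomorphism-invariant property of finite groups, decidable in polynomial time from the multiplication table, which is not definable in $\mathcal{L}^k_{\infty\omega}(\mathbf{Q}_2)$ for any $k$. In particular, it is not definable in fixed-point logic extended by any collection of unary and binary generalized quantifiers.
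\end{corollary}

A lower bound for the binary game is also one for the unary game. The converse fails as badly as it can, so the three levels of the hierarchy are all different on finite groups.

\begin{theorem}\label{strictThm}
For every prime $p$ and every $k \geq 2$ there are two non-isomorphic groups, of the same order $N \leq p^{40000k}$, on which Duplicator wins the unary game with $k$ pebbles, while Spoiler wins the binary game with 15 pebbles.
\end{theorem}

\noindent\textbf{Counterexample overview.} Our use of a high-rank bilinear map follows Mili\'cevi\'c's counterexample~\cite{Mil} to a conjecture of Tidor on approximately symmetric forms. That paper fixes a bilinear form $\rho$ of high rank and finds a multilinear form $\phi$ with a defect that no correction terms built from $\rho$ can remove. The analysis uses the bilinear regularity method of Gowers and Mili\'cevi\'c~\cite{GM}. Linear combinations of low rank are absorbed into a subspace, at a cost linear in their number, and the remaining forms can then be made to take any prescribed values.

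We also begin with one quasirandom bilinear map $\rho$, and we choose a trilinear form $\phi$ that is not a sum of correction terms built from $\rho$. It defines an extension of modules $\pi \colon X_\phi \to Q$ which does not split, and our two groups come from this extension and the split one. In~\cite{Mil} the regularity method shows that the defect persists. We use a similar argument to show that the defect cannot be seen from the pebbled elements. A regularity lemma places these elements in a small submodule $U \leq Q$ modulo which all relations have high rank, and a counting lemma extends splittings from $U$ to larger submodules. Since we need a number of pebbles proportional to the dimension, the lemmas of~\cite{Mil} do not apply as stated, and we prove our own.

The difficulty particular to the binary game is that Duplicator must commit to one map on all of $Q$ which is correct on every pair. She uses a \emph{non-linear} section of $\pi$ that is a homomorphism on each submodule generated by $U$ and one further element. Two homomorphisms that agree on the intersection of their domains always glue, so such a section passes every test on two elements. Three homomorphisms need not glue, which is why the section can exist although the extension does not split.

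Several ingredients have precedents. Comparing a twisted structure with an untwisted one is the method of~\cite{CFI,Hella96}. The map $\rho$ is an unbalanced lossless dimension expander, as studied in~\cite{GRX}. The potential in our regularity lemma resembles those behind the closures of Hrushovski~\cite{Hru} and of Alekhnovich and Razborov~\cite{AR}. Maps that are homomorphisms on cyclic submodules are known as homogeneous maps, and Theorem~\ref{strictThm} rests on the known fact that over matrix rings they are linear (see~\cite{FMP}).

\section{Preliminaries}

Throughout, $p$ is a prime and $k, r, n$ are integers with
\[k \geq 2, \qquad r \geq 11, \qquad n \geq 72rk.\]
All vector spaces are finite-dimensional over $\F_p$. We put $P = \F_p^r$, $V = \F_p^n$ and $W = \F_p^{5n}$.

We shall use two simple properties of the games. For fixed $d$ and $k$, a win for Duplicator is an equivalence relation on groups, because she can invert and compose her bijections. Also, if she wins on $G$ and $H$, then she wins on $G \times K$ and $H \times K$ for any finite group $K$, by playing the identity on $K$.\\

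\noindent\textbf{Sparse spaces of bilinear forms.} Let $E$ be a vector space. An element $z \in P \otimes E$ is a bilinear form on $P^* \times E^*$, and its rank is the least dimension of a subspace $E' \leq E$ with $z \in P \otimes E'$. We say that a subspace $R \leq P \otimes E$ is \emph{$(\theta, h)$-sparse} if
\[\dim\big(R \cap (P \otimes E')\big) \leq \theta \dim E' \qquad\text{for all } E' \leq E \text{ with } \dim E' \leq h.\]
This is a high-rank condition on several forms at once. For example, $R$ is $(1/3, 2)$-sparse exactly when each of its non-zero members has rank at least 3.

\begin{lemma}\label{rhoLemma}
There is a surjective linear map $\rho \colon P \otimes V \to W$ whose kernel is $(1/4, 36k)$-sparse.
\end{lemma}

\begin{proof}
Choose $\rho$ uniformly at random. Fix $1 \leq e \leq 36k$ and let $j = \lfloor e/4 \rfloor + 1$. There are at most $p^{en} \leq p^{4jn}$ subspaces $E \leq V$ of dimension $e$. Each $P \otimes E$ has at most $p^{rej}$ subspaces of dimension $j$, and each of these lies in $\ker\rho$ with probability $p^{-5jn}$. Since $re \leq n/2$, sparseness fails in dimension $e$ with probability at most $p^{-j(n - re)} \leq 2^{-n/2}$. The probability that some non-zero linear form on $W$ vanishes on the image of $\rho$ is at most $p^{5n - rn} \leq 2^{-6n}$. Finally, $36k \cdot 2^{-n/2} + 2^{-6n} < 1$.
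\end{proof}

We fix such a map and write $\rho(\lambda, v)$ for $\rho(\lambda \otimes v)$. Its kernel contains no element of rank one, so $v \mapsto \rho(\lambda, v)$ is injective for every $\lambda \neq 0$.\\

\noindent\textbf{Modules and groups.} Let $\Lambda = \F_p \oplus P$ be the commutative $\F_p$-algebra in which any two elements of $P$ have product zero. Its units are the elements outside $P$. All modules will be $\Lambda$-modules. Thus a module is a vector space $X$ with a bilinear map $P \times X \to X$ such that $\lambda(\nu x) = 0$ for all $\lambda, \nu \in P$ and $x \in X$. Letting $\lambda$ act as $1 + \lambda$, we obtain the semidirect product $G(X) = X \rtimes P$, with multiplication
\[(x, \lambda)(y, \nu) = (x + y + \lambda y, \lambda + \nu).\]
The subgroup $PX$ is central and has abelian quotient, so $G(X)$ has class at most 2. As $(x, \lambda)^j = (jx + \binom{j}{2}\lambda x, j\lambda)$, its exponent is $p$ when $p$ is odd. When $p = 2$ and $PX \neq 0$ the exponent is 4. An injective module homomorphism $X \to Y$ induces an injective group homomorphism $G(X) \to G(Y)$.

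Our basic module is $Q = V \oplus W$, with the action $\lambda(v, w) = (0, \rho(\lambda, v))$. For a submodule $U \leq Q$, let $S_U$ be its projection to $V$ and let $T_U = U \cap W$. Then $\dim U = \dim S_U + \dim T_U$ and $\rho(P \otimes S_U) = PU \leq T_U$. Hence $\rho$ induces a linear map
\[P \otimes (V/S_U) \to W/T_U.\]
We denote its kernel by $D_U$ and think of it as the space of relations modulo $U$. By the rank-nullity theorem, whenever $S_U \leq S \leq V$ we have
\begin{equation}\label{relCount}
\dim\big(D_U \cap (P \otimes (S/S_U))\big) = r\dim(S/S_U) - \dim\big((\rho(P \otimes S) + T_U)/T_U\big).
\end{equation}

\noindent\textbf{Bilinear regularity method.} We call a submodule $U \leq Q$ \emph{regular} if $D_U$ is $(1/3, 18k)$-sparse. The zero submodule is regular by Lemma~\ref{rhoLemma}.

\begin{lemma}[Regularity lemma]\label{regLemma}
Every set of at most $k$ elements of $Q$ lies in a regular submodule $U$ with $\dim S_U \leq 16k$.
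\end{lemma}

\begin{proof}
Let $S_0 \leq V$ and $T_0 \leq W$ be the spans of the $V$-components and the $W$-components of the given elements. Both have dimension at most $k$. For $S_0 \leq S \leq V$ define
\[U(S) = S \oplus (\rho(P \otimes S) + T_0), \qquad \kappa(S) = \dim\{z \in P \otimes S \colon \rho(z) \in T_0\}.\]
Each $U(S)$ is a submodule that contains the given elements. Among the subspaces $S \geq S_0$ that satisfy
\begin{equation}\label{potential}
\dim S \leq 16k \qquad\text{and}\qquad \kappa(S) \geq (\dim S - k)/3,
\end{equation}
choose one of largest dimension. There is such a subspace, since $S_0$ satisfies~\eqref{potential}.

Suppose that $U = U(S)$ is not regular. Then there is $S' > S$ with $\dim(S'/S) \leq 18k$ such that $D_U \cap (P \otimes (S'/S))$ has dimension greater than $\dim(S'/S)/3$. We have $\kappa(S) = r\dim S - \dim((\rho(P \otimes S) + T_0)/T_0)$, and likewise for $S'$, so by~\eqref{relCount} this dimension equals $\kappa(S') - \kappa(S)$. On the other hand, $\dim S' \leq 34k$, so Lemma~\ref{rhoLemma} applies to $S'$. Therefore
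\[\frac{\dim S' - k}{3} < \kappa(S') \leq \dim\big(\ker\rho \cap (P \otimes S')\big) + \dim T_0 \leq \frac{\dim S'}{4} + k.\]
This gives $\dim S' < 16k$. Thus $S'$ satisfies~\eqref{potential}, contrary to the choice of $S$.
\end{proof}

A move of Spoiler adds two generators. This may destroy regularity, but a weaker form of it survives.

\begin{lemma}\label{twoMore}
Let $U \leq Q$ be regular, let $q_1, q_2 \in Q$ and let $U' = U + \Lambda q_1 + \Lambda q_2$. Then $D_{U'}$ is $(2, 16k)$-sparse.
\end{lemma}

\begin{proof}
Put $j = \dim(S_{U'}/S_U) \leq 2$. We have $U' = U + \F_p q_1 + \F_p q_2 + \rho(P \otimes S_{U'})$ and $\rho(P \otimes S_U) \leq U$. Hence $\dim(U'/U) \leq 2 + rj$, and so $\dim(T_{U'}/T_U) \leq 2 + (r-1)j$.

Let $S_{U'} \leq S \leq V$ be such that $e = \dim(S/S_{U'})$ satisfies $1 \leq e \leq 16k$. As $e + j \leq 18k$, the regularity of $U$ and~\eqref{relCount} show that the image of $\rho(P \otimes S)$ in $W/T_U$ has dimension at least $(r - 1/3)(e + j)$. Its image in $W/T_{U'}$ therefore has dimension at least
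\[(r - 1/3)(e + j) - 2 - (r-1)j \geq re - e/3 - 2.\]
By~\eqref{relCount} for $U'$, the space $D_{U'} \cap (P \otimes (S/S_{U'}))$ has dimension at most $\lfloor e/3 \rfloor + 2 \leq 2e$.
\end{proof}

The weaker condition is still enough to solve equations. For a linear map $L \colon E \to W^*$, define the linear map $\Theta L \colon P \otimes E \to V^*$ by
\[\big(\Theta L(\lambda \otimes x)\big)(y) = (Lx)\big(\rho(\lambda, y)\big) \qquad (\lambda \in P,\ x \in E,\ y \in V).\]

\begin{lemma}[Counting lemma]\label{countLemma}
Let $\dim E \leq 16k$ and let $R \leq P \otimes E$ be $(2, 16k)$-sparse. As $L$ ranges over $\on{Hom}(E, W^*)$, the restriction $\Theta L|_R$ takes every value in $\on{Hom}(R, V^*)$ equally often.
\end{lemma}

\begin{proof}
The map $L \mapsto \Theta L|_R$ is linear, so we need only show that it is surjective. Suppose that it is not. Since $\on{Hom}(R, V^*) = (R \otimes V)^*$, some non-zero tensor $t \in R \otimes V \leq P \otimes E \otimes V$ is annihilated by every $\Theta L$. Move the factor $E$ to the front and write
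\[t = \sum_{i=1}^e x_i \otimes t_i \qquad (x_i \in E,\ t_i \in P \otimes V)\]
with $e$ minimal. Then $x_1, \dots, x_e$ are linearly independent, so are $t_1, \dots, t_e$, and $1 \leq e \leq 16k$. The value of $\Theta L$ at $t$ is $\sum_i (Lx_i)(\rho(t_i))$. The forms $Lx_i \in W^*$ can be chosen arbitrarily, so $\rho(t_i) = 0$ for every $i$.

Let $E'$ be the span of the $x_i$. The tensor $t$ belongs to
\[(R \otimes V) \cap (P \otimes E' \otimes V) = \big(R \cap (P \otimes E')\big) \otimes V,\]
and $\dim(R \cap (P \otimes E')) \leq 2e$. Hence $t \in P \otimes E' \otimes Y$ for some $Y \leq V$ with $\dim Y \leq 2e \leq 32k$. It follows that $t_1, \dots, t_e$ all lie in $\ker\rho \cap (P \otimes Y)$. By Lemma~\ref{rhoLemma} this space has dimension at most $e/2$, which contradicts their independence.
\end{proof}

\section{Example}

Given a trilinear form $\phi \colon P \times V \times V \to \F_p$, let $X_\phi$ be the space $V \oplus W \oplus W^* \oplus V^*$ with the action
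\begin{equation}\label{action}
\lambda(v, w, a, b) = \Big(0,\ \rho(\lambda, v),\ 0,\ a(\rho(\lambda, \cdot)) + \phi(\lambda, v, \cdot)\Big).
\end{equation}
Each $\lambda \in P$ maps $X_\phi$ into $W \oplus V^*$ and annihilates that subspace, so $X_\phi$ is a module. Our examples are the groups $G_\phi = G(X_\phi)$, which have order $p^{12n + r}$.

The projection $\pi \colon X_\phi \to Q$ is a module homomorphism. Its kernel $M = W^* \oplus V^*$ does not depend on $\phi$, and $X_0 = Q \oplus M$ as a module. Let $\iota \colon Q \to X_\phi$ be the linear map $(v, w) \mapsto (v, w, 0, 0)$. A \emph{splitting} over a submodule $U \leq Q$ is a module homomorphism $\sigma \colon U \to X_\phi$ with $\pi\sigma = \on{id}_U$. Every splitting satisfies
\begin{equation}\label{socle}
\sigma(T_U) \leq W \oplus V^*.
\end{equation}
Indeed, for $w \in T_U$ the element $\sigma(w) = (0, w, a, b)$ is annihilated by $P$. Thus $a$ vanishes on the image of $\rho$, which is all of $W$.

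We call $\phi$ \emph{decomposable} if there are bilinear forms $\beta_1, \beta_2 \colon W \times V \to \F_p$ such that
\[\phi(\lambda, x, y) = \beta_1(\rho(\lambda, x), y) + \beta_2(\rho(\lambda, y), x)\]
for all $\lambda, x, y$. At most $p^{10n^2}$ of the $p^{rn^2}$ trilinear forms are decomposable, so some are not. We begin by checking that these give groups different from $G_0$.

\begin{lemma}\label{nonIso}
\begin{itemize}
\item[\textbf{(i)}] For every $\phi$, the only abelian subgroup of index $p^r$ in $G_\phi$ is $X_\phi$.
\item[\textbf{(ii)}] If $\phi$ is not decomposable, then $\dim\on{End}_\Lambda X_\phi < \dim\on{End}_\Lambda X_0$ and $G_\phi \not\cong G_0$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Proof of (i).} A non-zero $\lambda \in P$ acts on $X_\phi$ with rank at least $n$, because $\rho(\lambda, \cdot)$ is injective. The centralizer of an element outside $X_\phi$ therefore has index at least $p^n > p^r$ in $G_\phi$. No such element can lie in an abelian subgroup of index $p^r$.\\

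\noindent\textbf{Proof of (ii).} Suppose that $\sigma$ is a splitting over the whole of $Q$. Let $Lx$ be the $W^*$-component of $\sigma(x, 0)$, and let $Kw$ be the $V^*$-component of $\sigma(0, w)$. Comparing the $V^*$-components in $\lambda\sigma(x, 0) = \sigma(0, \rho(\lambda, x))$ gives
\[(Lx)(\rho(\lambda, y)) + \phi(\lambda, x, y) = \big(K\rho(\lambda, x)\big)(y),\]
so $\phi$ is decomposable. Hence there is no such splitting.

We finish with a standard count (compare~\cite{Miyata}). Write $h(A, B) = \dim\on{Hom}_\Lambda(A, B)$. The left exactness of $\on{Hom}$ gives
\begin{align*}
h(X_\phi, X_\phi) &\leq h(M, X_\phi) + h(Q, X_\phi),\\
h(M, X_\phi) &\leq h(M, M) + h(M, Q),\\
h(Q, X_\phi) &< h(Q, M) + h(Q, Q).
\end{align*}
The last inequality is strict because $\on{id}_Q$ does not lift to $X_\phi$. Together they give $h(X_\phi, X_\phi) < h(X_0, X_0)$. Now $\on{End}_\Lambda X_\phi$ is the ring of endomorphisms of the subgroup $X_\phi$ that commute with conjugation by $G_\phi$. By \textbf{(i)}, its dimension is an isomorphism invariant of $G_\phi$.
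\end{proof}

The main work is to describe one round of Duplicator's strategy. The following theorem holds for every $\phi$.

\begin{theorem}\label{roundThm}
Let $U \leq Q$ be a regular submodule and let $\sigma$ be a splitting over $U$. Then there is a map $f \colon Q \to X_\phi$, with $\pi f = \on{id}_Q$ and $f|_U = \sigma$, that has the following property. Whenever $Z \subseteq Q$ satisfies $|Z| \leq k$ and $|Z \setminus U| \leq 2$, there are a regular submodule $U^+ \supseteq Z$ and a splitting $\sigma^+$ over $U^+$ that agrees with $f$ on $Z$.
\end{theorem}

\begin{proof}
We first construct $f$. This step uses only that the non-zero elements of $D_U$ have rank at least 3.

\begin{claim}\label{sectionClaim}
There is a map $f \colon Q \to X_\phi$ whose restriction to $U + \Lambda q$ is a splitting that extends $\sigma$, for every $q \in Q$.
\end{claim}

\begin{proof}
Let $W'$ be a complement of $T_U$ in $W$. Then $U + W = U \oplus W'$ as modules, so we may extend $\sigma$ to a splitting over $U + W$ by using $\iota$ on $W'$. Extend this further to a linear map $s \colon Q \to X_\phi$ with $\pi s = \on{id}_Q$. Write $\bar q$ for the image of $q$ in $Q/(U + W) = V/S_U$. The expression $\lambda s(q) - s(\lambda q)$ is bilinear in $(\lambda, q) \in P \times Q$ and vanishes when $q \in U + W$. It therefore defines a linear map
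\[\Delta \colon P \otimes (V/S_U) \to X_\phi, \qquad \Delta(\lambda \otimes \bar q) = \lambda s(q) - s(\lambda q).\]

Let $\mathcal{A}$ be the set of submodules of the form $U + \Lambda q$ with $\bar q \neq 0$. For each $A \in \mathcal{A}$ fix one such generator $q_A$. Every $y \in A$ can be written as
\begin{equation}\label{normalForm}
y = u + cq_A + \lambda q_A \qquad (u \in U,\ c \in \F_p,\ \lambda \in P).
\end{equation}
This expression is unique. Indeed, if $cq_A + \lambda q_A \in U$, then $c\bar q_A = 0$ and so $c = 0$. Then $\lambda \otimes \bar q_A$ is an element of $D_U$ of rank at most one, so $\lambda = 0$. Hence $A = U \oplus \Lambda q_A$ with $\Lambda q_A$ free, and the formula
\begin{equation}\label{sigmaA}
\sigma_A(y) = \sigma(u) + cs(q_A) + \lambda s(q_A) = s(y) + \Delta(\lambda \otimes \bar q_A)
\end{equation}
defines a splitting over $A$ that extends $\sigma$.

We check that these splittings are compatible. Let $A, B \in \mathcal{A}$ be distinct and let $y \in A \cap B$. If $\bar y \neq 0$, then $c \neq 0$ in~\eqref{normalForm}, so $c + \lambda$ is a unit and $A = U + \Lambda y$. The same holds for $B$, contrary to $A \neq B$. Thus $\bar y = 0$ and
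\[y = u + \lambda q_A = u' + \lambda' q_B\]
for some $u, u' \in U$ and $\lambda, \lambda' \in P$. Then $\lambda q_A - \lambda' q_B \in U \cap W = T_U$, so $\lambda \otimes \bar q_A - \lambda' \otimes \bar q_B$ lies in $D_U$. It has rank at most two, so it is zero. By~\eqref{sigmaA}, $\sigma_A(y) = \sigma_B(y)$.

We may therefore put $f = \sigma_A$ on each $A \in \mathcal{A}$, and $f = s$ at all remaining points. If $q$ belongs to some $A \in \mathcal{A}$, then $U + \Lambda q \leq A$ and the conclusion holds. Otherwise $q \in U + W$. In that case $U + \Lambda q = U + \F_p q$, and this submodule meets each $A \in \mathcal{A}$ exactly in $U$. So $f$ agrees with $s$ on it, and $s$ is a splitting over $U + W$.
\end{proof}

Next we use the counting lemma to extend splittings.

\begin{claim}\label{extensionClaim}
Let $U_1 \leq U_2$ be submodules of $Q$. Suppose that $D_{U_1}$ is $(2, 16k)$-sparse and that $\dim(S_{U_2}/S_{U_1}) \leq 16k$. Then every splitting $\sigma_1$ over $U_1$ extends to a splitting over $U_2$.
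\end{claim}

\begin{proof}
Choose a vector subspace $E \leq U_2$ that projects isomorphically onto $S_{U_2}/S_{U_1}$, and let
\[R = \Big\{\sum_i \lambda_i \otimes x_i \in P \otimes E \colon \sum_i \lambda_i x_i \in U_1\Big\}.\]
The sums $\sum_i \lambda_i x_i$ lie in $W$, so the condition says that they lie in $T_{U_1}$. The projection thus identifies $R$ with $D_{U_1} \cap (P \otimes (S_{U_2}/S_{U_1}))$, and $R$ is $(2, 16k)$-sparse. Define a linear map $\delta$ on $R$ by
\[\delta\Big(\sum_i \lambda_i \otimes x_i\Big) = \sigma_1\Big(\sum_i \lambda_i x_i\Big) - \sum_i \lambda_i \iota(x_i).\]
Both terms on the right lie in $W \oplus V^*$, by~\eqref{socle} and~\eqref{action}, and they have the same image under $\pi$. So $\delta$ takes values in $V^*$. Lemma~\ref{countLemma} gives $L \colon E \to W^*$ with $\Theta L|_R = \delta$.

Regard $W^*$ as a subspace of $X_\phi$. Then $\lambda(Lx) = \Theta L(\lambda \otimes x)$ by~\eqref{action}. Hence the linear map $\tau = \iota|_E + L$ satisfies $\pi\tau = \on{id}_E$ and
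\begin{equation}\label{tauEq}
\sum_i \lambda_i \tau(x_i) = \sigma_1\Big(\sum_i \lambda_i x_i\Big) \qquad\text{whenever } \sum_i \lambda_i \otimes x_i \in R.
\end{equation}
Define a map on $U_1 + \Lambda E$ by
\[u + x + \sum_i \lambda_i x_i \ \mapsto\ \sigma_1(u) + \tau(x) + \sum_i \lambda_i \tau(x_i) \qquad (u \in U_1,\ x, x_i \in E,\ \lambda_i \in P).\]
To see that it is well defined, suppose that the left side is zero. Projecting to $V/S_{U_1}$ shows that $x = 0$. Then $\sum_i \lambda_i x_i = -u \in U_1$, and the right side is zero by~\eqref{tauEq}. The map is linear and commutes with the action of $P$, so it is a splitting that extends $\sigma_1$.

Finally, $U_1 + \Lambda E$ is a submodule of $U_2$ with the same projection to $V$. Hence $U_2 = (U_1 + \Lambda E) \oplus W'$ for some $W' \leq W$, and we complete the extension by using $\iota$ on $W'$.
\end{proof}

Let $f$ be the map given by Claim~\ref{sectionClaim}, and let $Z$ be as in the statement. Choose $q_1, q_2 \in Q$ with $Z \setminus U \subseteq \{q_1, q_2\}$. Put $A_i = U + \Lambda q_i$ and $U_1 = A_1 + A_2$. The restrictions of $f$ to $A_1$ and to $A_2$ are splittings, and they agree on $A_1 \cap A_2$. Therefore
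\[\sigma_1(y_1 + y_2) = f(y_1) + f(y_2) \qquad (y_1 \in A_1,\ y_2 \in A_2)\]
is a well-defined splitting over $U_1$. It agrees with $f$ on $A_1 \cup A_2$, which contains $Z$. By Lemma~\ref{twoMore}, $D_{U_1}$ is $(2, 16k)$-sparse.

Apply Lemma~\ref{regLemma} to $Z$ to obtain a regular submodule $U^+ \supseteq Z$ with $\dim S_{U^+} \leq 16k$. Claim~\ref{extensionClaim} extends $\sigma_1$ to a splitting over $U_1 + U^+$. We take $\sigma^+$ to be its restriction to $U^+$.
\end{proof}

The submodule $U^+$ need not contain $U$. This is what keeps the dimensions from growing during the game. We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{mainThm}]
We show that, for every $\phi$, Duplicator wins the binary game with $k$ pebbles on $G_0$ and $G_\phi$. Write the elements of $G_0$ as $(q + \xi, \lambda)$, with $q \in Q$, $\xi \in M$ and $\lambda \in P$. Duplicator maintains a regular submodule $U$ and a splitting $\sigma$ over it, such that every pebbled element $(q + \xi, \lambda)$ has $q \in U$ and is paired with $(\sigma(q) + \xi, \lambda) \in G_\phi$. She starts with $U = 0$.

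While this holds she has not lost. Indeed, $q + \xi \mapsto \sigma(q) + \xi$ is an injective module homomorphism $U \oplus M \to X_\phi$. The pebbled correspondence is thus a restriction of an injective group homomorphism $G(U \oplus M) \to G_\phi$.

In the next round she takes $f$ from Theorem~\ref{roundThm} and plays
\[F(q + \xi, \lambda) = (f(q) + \xi, \lambda).\]
This is a bijection, because $\pi f = \on{id}_Q$. It respects all pebbles on the board and does not depend on which of them Spoiler picks up. After his move, let $Z$ be the set of $Q$-components of the pebbled elements of $G_0$. Then $|Z| \leq k$ and $|Z \setminus U| \leq 2$, so the pair $(U^+, \sigma^+)$ restores her invariant.

Now take $r = 11$, $n = 792k$ and a form $\phi$ that is not decomposable. The groups $G_0$ and $G_\phi$ have order $p^{9504k + 11} \leq p^{10000k}$, and they are not isomorphic by Lemma~\ref{nonIso}.
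\end{proof}

\begin{proof}[Proof of Theorem~\ref{manyThm}]
Take $n = \lfloor m/13 \rfloor$ and $r = \lfloor n/(72k) \rfloor$. If $C$ is large enough, then $290 \leq r \leq n$. By the previous proof, Duplicator wins on any two of the $p^{rn^2}$ groups $G_\phi$.

By Lemma~\ref{nonIso}\textbf{(i)}, an isomorphism $G_\phi \to G_{\phi'}$ maps $X_\phi$ onto $X_{\phi'}$. It therefore induces invertible linear maps $\psi \colon X_\phi \to X_{\phi'}$ and $\alpha \colon P \to P$ with $\psi(\lambda x) = \alpha(\lambda)\psi(x)$. The triple $(\phi, \psi, \alpha)$ determines the action on $X_{\phi'}$, and hence determines $\phi'$. So each isomorphism type arises from at most $p^{144n^2 + r^2} \leq p^{145n^2}$ forms. There are thus at least $p^{(r - 145)n^2} \geq p^{rn^2/2} \geq p^{cm^3/k}$ types.

To reach the order $p^m$, multiply each group by $\F_p^{m - 12n - r}$. The products remain pairwise non-isomorphic by the Krull--Remak--Schmidt theorem.
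\end{proof}

\begin{proof}[Proof of Corollary~\ref{ptimeCor}]
Consider the following property of a finite group. It is the direct product of a 3-group $H$ and a group of order $2^j$ for some $j \geq 0$; the group $H$ has exactly one elementary abelian normal subgroup $X$ with $H/X \cong \F_3^{11}$; and the coefficient of $2^j$ in the binary expansion of $\dim\on{End}_H X$ is 1.

This can be decided in polynomial time. The two Sylow subgroups are found from the orders of the elements. The group $H$ has a generating set of size at most $\log_3 |H|$, which can be found greedily, so the homomorphisms $H \to \F_3^{11}$ can be listed by trying at most $|H|^{11}$ assignments. The dimension of $\on{End}_H X$ is computed by linear algebra.

Given $k$, let $G_0$ and $G_\phi$ be the groups of Theorem~\ref{mainThm} for $p = 3$. By Lemma~\ref{nonIso}, the two dimensions differ in the coefficient of some $2^j$. Let $K$ be cyclic of order $2^j$. Exactly one of $G_0 \times K$ and $G_\phi \times K$ has the property. Duplicator wins the binary game with $k$ pebbles on them, so by Hella's theorem no sentence of $\mathcal{L}^k_{\infty\omega}(\mathbf{Q}_2)$ defines it. On finite structures, every sentence of fixed-point logic with quantifiers of arity at most 2 is equivalent to a sentence of $\mathcal{L}^k_{\infty\omega}(\mathbf{Q}_2)$ for some $k$~\cite{Hella96}. This gives the last assertion.
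\end{proof}

For the final theorem we enlarge the groups so that one element encodes two.

\begin{proof}[Proof of Theorem~\ref{strictThm}]
Carry out the construction with $2k$ in place of $k$, with $r = 11$ and $n = 1584k$, and choose a form $\phi$ that is not decomposable. Let $\Gamma = P \times \on{SL}_2(\F_p)$. For a module $X$, let $(\lambda, g) \in \Gamma$ act on $X^2 = X \otimes \F_p^2$ as $(1 + \lambda) \otimes g$. Put
\[H_0 = X_0^2 \rtimes \Gamma, \qquad H_\phi = X_\phi^2 \rtimes \Gamma.\]
Their common order is at most $p^{24n + 14} \leq p^{40000k}$.

These groups are not isomorphic. Let $X$ be $X_0$ or $X_\phi$, and let $\gamma = (\lambda, g)$ be a non-identity element of $\Gamma$. Then $\gamma - 1$ has rank at least $n$ on $X^2$. If $g \neq 1$ this is already true on the quotient $V^2$, and if $g = 1$ it follows from the injectivity of $\rho(\lambda, \cdot)$. As $p^n > |\Gamma|$, the proof of Lemma~\ref{nonIso}\textbf{(i)} shows that $X^2$ is the only abelian subgroup of index $|\Gamma|$. The group $\on{SL}_2(\F_p)$ spans the algebra of $2 \times 2$ matrices, so $\on{End}_\Gamma(X^2) \cong \on{End}_\Lambda X$. By Lemma~\ref{nonIso}\textbf{(ii)}, the dimension of this ring separates $H_0$ from $H_\phi$.

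In the unary game, Duplicator follows the strategy from the proof of Theorem~\ref{mainThm}. She applies the map $q + \xi \mapsto f(q) + \xi$ to both coordinates of $X_0^2$, and the identity to $\Gamma$. The $k$ pebbled elements have at most $2k$ components in $Q$, and each round introduces at most two new ones, so Theorem~\ref{roundThm} applies in every round. The pebbled correspondence is always a restriction of the injective homomorphism $(U \oplus M)^2 \rtimes \Gamma \to H_\phi$ induced by her current splitting. Hence she wins.

In the binary game, Spoiler first pebbles 13 generators of $\Gamma \leq H_0$, namely a basis of $P$ and the two elementary matrices
\[g_1 \colon (x, y) \mapsto (x + y, y), \qquad g_2 \colon (x, y) \mapsto (x, x + y).\]
He then picks up the last two pairs of pebbles, and Duplicator plays a bijection $F \colon H_0 \to H_\phi$. Suppose that no placement wins for him. Then, for each $h \in H_0$, the 13 pebbled pairs together with $h \mapsto F(h)$ define a homomorphism on $\langle\Gamma, h\rangle$. He may put the last pebble on any element of this subgroup, so $F$ must coincide with that homomorphism. Thus $F$ is a homomorphism on every subgroup $\langle\Gamma, h\rangle$.

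Take $h = (x, y) \in X_0^2$. Applying $g_1 - 1$ and $g_2 - 1$, we see that $\langle\Gamma, h\rangle$ contains $(y, 0)$ and $(0, x)$, and then also $(0, y)$ and $(x, 0)$. As $x$ and $y$ are arbitrary, $F$ is a homomorphism on $X_0 \times 0$ and on $0 \times X_0$, and
\[F(x, y) = F(x, 0)F(0, y) = F(0, y)F(x, 0).\]
So $F$ is a homomorphism on $X_0^2$. It is also one on $\Gamma$, and for $h \in X_0^2$ and $\gamma \in \Gamma$ we have $F(h\gamma) = F(h)F(\gamma)$ and $F(\gamma h\gamma^{-1}) = F(\gamma)F(h)F(\gamma)^{-1}$. Hence $F$ is an isomorphism $H_0 \to H_\phi$, which is impossible. Spoiler therefore wins with 15 pebbles.
\end{proof}

\end{document}
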